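\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\Tr}{\operatorname{Tr}}

\title{On the singularity of symmetric random tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F_n$ be a form of fixed degree $d$ in $n$ variables with independent Rademacher coefficients. We show that for every $d\ge7$,
\[\mb P[F_n=0\text{ is a smooth hypersurface over }\mb C]\to1\quad\text{as }n\to\infty.\]
For coefficients uniform on $\{0,1\}$ the same holds for every $d\ge5$. The case $d=2$ of this statement is the theorem of Costello, Tao, and Vu on the invertibility of symmetric random matrices. We also prove a Bertini theorem in large dimension: for $d\ge2p+1$, the proportion of smooth hypersurfaces of degree $d$ in $\mb P^{n-1}$ over $\mb F_p$ tends to $\prod_{k\ge1}(1-p^{-k})$.

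The main ingredient is a structure theorem for the singular locus modulo a small prime. It rests on a covering lemma for varieties that impose few conditions on quadrics.
\end{abstract}

\maketitle

\section{Introduction}

Let $A_n$ be an $n\times n$ symmetric matrix with independent Rademacher entries on and above the diagonal. Costello, Tao, and Vu \cite{CTV} proved Weiss's conjecture that $A_n$ is invertible with probability $1-o(1)$. Their bound was improved in \cite{Ngu12,Ver,FJ,CMMM}. Jain, Sah, and Sawhney \cite{JSS} then showed that the smallest singular value satisfies
\[\mb P[s_n(A_n)\le\epsilon/\sqrt n]\le C\epsilon^{1/8}+2\exp(-cn^{1/2}(\log n)^{1/4}),\]
and pointed to the expected bounds $O(\epsilon)$ and $\exp(-\Omega(n))$ for the two terms. Both were obtained by Campos, Jenssen, Michelen, and Sahasrabudhe \cite{CJMS1,CJMS2}. More recently, the exponential singularity bound has been proved without moment assumptions \cite{LYY}, and the singularity probability of $A_n$ has been shown to be $(1/2+o(1))^n$ \cite{OAI}.

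This paper concerns the same question for symmetric tensors of higher order. Given an integer-valued random variable $\xi$, let
\[F=F_n=\sum_{|\alpha|=d}\xi_\alpha x^\alpha\in\mb Z[x_1,\dots,x_n],\]
where the $\xi_\alpha$ are independent copies of $\xi$. A \emph{singular point} of $F$ is a point of projective space at which $F$ and all its partial derivatives vanish. We say that $F$ is \emph{singular} if it has a singular point over $\mb C$, that is, if its discriminant is zero. For $d=2$, this says that the Hessian of $F$ is not invertible, and the Hessian is a symmetric matrix with independent entries on and above the diagonal.

For $d\ge3$, the methods of the papers above meet two obstacles. First, they use the fact that the determinant is quadratic in the last row. The discriminant has degree $n(d-1)^{n-1}$, and there is no Schur complement to decouple. Second, a singular rational matrix has a rational kernel vector, whereas a singular point of $F$ may have degree exponential in $n$ over $\mb Q$.

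The closest earlier work treats the opposite regime, in which $n$ is fixed and $d$ grows. There, Poonen \cite{Poo} found the density of smooth hypersurfaces over a finite field, and Ono and Swaminathan \cite{OS} addressed a conjecture of Browning and Sawin \cite{BS} on hypersurfaces with sign coefficients. Nguyen \cite{Ngu16} studied the real condition number of systems of \emph{independent} random forms. We know of no earlier proof that $F_n$ is nonsingular with high probability for any fixed $d\ge3$. Our first main result gives this in all but finitely many degrees.

\begin{theorem}\label{thm:main}
Let $\xi$ be an integer-valued random variable, and let $p$ be a prime such that $\xi$ is not constant modulo $p$. Fix $d\ge2p+1$. If $\xi$ is not uniform modulo $p$, assume also that $d\ge7$. Then
\[\lim_{n\to\infty}\mb P[F_n\text{ is singular}]=0.\]
In particular, this holds for all $d\ge7$ if $\xi$ is Rademacher, and for all $d\ge5$ if $\xi$ is uniform on $\{0,1\}$.
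\end{theorem}

Over a prime field we determine the limiting probability.

\begin{theorem}\label{thm:bertini}
Fix a prime $p$ and $d\ge2p+1$. A uniformly random form of degree $d$ in $n$ variables over $\mb F_p$ has no singular point over $\overline{\mb F}_p$ with probability tending to $\prod_{k\ge1}(1-p^{-k})$ as $n\to\infty$.
\end{theorem}

Singular points of bounded degree, and in particular rational ones, can be excluded for every $d\ge3$.

\begin{theorem}\label{thm:bounded}
Fix $d\ge3$, $L\ge1$, and a nonconstant integer-valued $\xi$. The probability that $F_n$ has a singular point of degree at most $L$ over $\mb Q$ tends to $0$.
\end{theorem}

\begin{remark}
(1) No moment assumption is made on $\xi$.

(2) Poonen's density for fixed $n$ and $d\to\infty$ is $\prod_{k=1}^n(1-p^{-k})$. Theorem~\ref{thm:bertini} shows that the limit of this product is already correct when $d$ stays fixed.

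(3) Theorem~\ref{thm:main} falls short of what we expect in two ways. It leaves open $3\le d\le6$ for signs and $d\in\{3,4\}$ for bits. It also gives no rate, although the probability should be exponentially small. For bits it is at least $2^{-n}$, the probability of a singular point at $(1:0:\dots:0)$.
\end{remark}

The proof uses two primes. Modulo $p$, we show that the singular scheme has bounded length with probability close to $1$. This bounds the degree of every singular point in characteristic zero. Points of bounded degree are then excluded modulo a second, much larger prime.

To bound the length, we use Poonen's observation \cite{Poo} that the coefficients of $p$-th powers perturb the partial derivatives independently. For fixed $d$ this is not enough, because B\'ezout's theorem allows exponentially many candidate points. The perturbations handle only those varieties which impose more than $C_0n$ conditions on quadrics, for a large constant $C_0$. The main new step, in Section~\ref{sec:structure}, covers all other varieties by a short list of graphs of rational maps. A growth estimate for subspaces of fields then beats the union bound over this list. The split is modelled on the one between thin and thick subspaces in \cite{KKS}. Multiplicities are treated in Section~\ref{sec:mult}. Since $d$ is fixed, the coefficients of $F$ do not directly randomize jets of high order, and we recover this randomness from the coordinate functions.

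\subsection{Notation}
Put $m=n-1$ and $f(x_1,\dots,x_m)=F(x_1,\dots,x_m,1)$. Thus $f$ has an independent coefficient $\xi_\mu$ for each monomial $\mu$ of degree at most $d$. For a prime $\ell$, let $\mc Z_\ell\subseteq\mb P^{n-1}_{\mb F_\ell}$ be the scheme defined by $F$ and its partial derivatives. By Euler's identity, its part $Z_\ell$ in the chart $x_n\ne0$ is defined by $f,\partial_1f,\dots,\partial_mf$. The $n$ coordinate charts all have the same law.

A \emph{variety} is an integral closed subscheme of $\mb A^m_{\mb F_p}$. This includes closed points, whose degree is the degree of the residue field. For a variety $Y$, let $K_Y$ be its function field and $z_1,\dots,z_m\in K_Y$ its coordinates. For $J\subseteq[m]$, let $U_J$ be the span of $1$ and the $z_i$ with $i\in J$, and put $U=U_{[m]}$. Spans and dimensions of subspaces are over the prime field. For subspaces $A,B$ of a ring, $AB$ is the span of their pairwise products.

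We write $\mc L(X)=\sup_x\mb P[X=x]$, and
\[\beta_\ell=\mc L(\xi\bmod\ell),\qquad\rho_\ell=\max_{a\not\equiv0}\big|\mb E\exp(2\pi ia\xi/\ell)\big|.\]
Both are less than $1$ if $\xi$ is not constant modulo $\ell$. We drop the subscript when $\ell=p$. Asymptotic notation refers to $n\to\infty$ with all other parameters fixed, and $n$ is always sufficiently large.

\section{Preliminaries}\label{sec:prelim}

We use Odlyzko's bound \cite{Odl}. Suppose that a vector over a field has independent coordinates, each with $\mc L\le\beta$. Then it lies in a given affine subspace of codimension $h$ with probability at most $\beta^h$.

We also use Fourier inversion. Let $v_1,\dots,v_N$ lie in a finite $\mb F_\ell$-vector space $G$. Suppose that each nonzero linear functional on $G$ is nonzero on at least $M\ge1$ of them. Then, for independent copies $\xi_i$ of $\xi$ and every $v\in G$,
\begin{equation}\label{eq:fourier}
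\Big|\mb P\Big[\sum_i\xi_iv_i=v\Big]-\frac1{|G|}\Big|\le\rho_\ell^M.
\end{equation}

The next lemma uses H\"older's inequality in the manner of Hal\'asz \cite{Hal}.

\begin{lemma}\label{lem:holder}
Let $K$ be a field of characteristic $p$. Let $a_1,\dots,a_M\in K$ be nonzero, and let $b_1,\dots,b_N\in K$ span a space of dimension at least $h$. Then, for independent copies $\xi_{ij}$ of $\xi$,
\[\mc L\Big(\sum_{i,j}\xi_{ij}a_ib_j\Big)\le p^{-h}+\rho^M.\]
\end{lemma}
\begin{proof}
Let $\lambda$ be a uniformly random linear functional on the span of the $a_ib_j$. Put $\phi_i(\lambda)=1$ if $\lambda(a_ib_j)=0$ for all $j$, and $\phi_i(\lambda)=\rho$ otherwise. The first case has probability at most $p^{-h}$. By Fourier inversion and H\"older's inequality, the left side is at most
\[\mb E\prod_i\phi_i\le\prod_i(\mb E\phi_i^M)^{1/M}\le p^{-h}+\rho^M.\qedhere\]
\end{proof}

Hou, Leung, and Xiang \cite{HLX} proved the following linear form of Kneser's theorem. Let $A,B$ be nonzero finite-dimensional $\mb F_p$-subspaces of a field $K$, and let $H$ be the subfield $\{x\in K:xAB\subseteq AB\}$. Then $\dim AB\ge\dim A+\dim B-\dim H$.

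\begin{lemma}[Growth]\label{lem:growth}
Let $T$ be a finite-dimensional $\mb F_p$-subspace that contains $1$ and generates a field $K$. Then $T^2=K$ or $\dim T^2\ge\frac32\dim T$.
\end{lemma}
\begin{proof}
Let $H$ be the stabilizer of $T^2$. If $HT=H$, then $T\subseteq H$, so $K=H\subseteq T^2$. Otherwise $HT$ has dimension at least $2$ over $H$. The cited theorem with $A=T$ and $B=HT$ then gives $\dim T^2\ge\dim T+\frac12\dim HT$.
\end{proof}

Next we record a weighted version of Poonen's argument of cutting by one hypersurface at a time.

\begin{lemma}[Cutting]\label{lem:cut}
Let $V$ be a variety of dimension $u$. Let $\mc W$ be a family of subvarieties of $V$ that is closed under passing to larger subvarieties of $V$. Let $G_1,\dots,G_N$, with $N\ge u$, be random polynomials of degree at most $d$. Suppose that, for some $\theta\le1$ and all $W\in\mc W$ and $i\in[N]$,
\[\mb P[G_i|_W=0\mid G_1,\dots,G_{i-1}]\le\theta.\]
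Then the probability that all the $G_i$ vanish on a common member of $\mc W$ is at most
\[\deg V\cdot\binom N{\le u}d^u\theta^{N-u}.\]
\end{lemma}
\begin{proof}
Grow a tree with root $V$, keeping only nodes in $\mc W$. If $G_i$ vanishes on a node $W$ at level $i-1$, its only child is $W$. Otherwise its children are the components of $W\cap\{G_i=0\}$. These have codimension one in $W$ and total degree at most $d\deg W$.

Let $\Delta_{i,a}$ be the expected total degree of the nodes at level $i$ that have codimension $a$ in $V$. Then $\Delta_{i,a}\le\theta\Delta_{i-1,a}+d\Delta_{i-1,a-1}$, so $\Delta_{N,a}\le\deg V\binom Nad^a\theta^{N-a}$. A member of $\mc W$ on which all the $G_i$ vanish lies in some node at level $N$. Now sum over $a\le u$.
\end{proof}

Finally, suppose that $d\ge2p+1$. The monomials $\mu^p$ and $x_i\mu^p$ with $\deg\mu\le2$ are distinct and have degree at most $d$. Separating them from the other monomials gives, modulo $p$,
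\begin{equation}\label{eq:frob}
f=f_*+g_0^p+\sum_{i=1}^mx_ig_i^p,\qquad\partial_if=\partial_if_*+g_i^p.
\end{equation}
Here $f_*,g_0,\dots,g_m$ are independent. Each $g_i$ is a copy of the polynomial $g$ of degree at most $2$ whose coefficients are independent copies of $\xi$. Condition on $f_*$, and reveal $\partial_1f,\dots,\partial_mf,f$ in this order. Since taking $p$-th powers is injective on a field,
\begin{equation}\label{eq:step}
\text{each of these vanishes on a given variety $W$ with conditional probability at most }\mc L(g|_W).
\end{equation}

\section{The singular locus modulo $p$}\label{sec:structure}

Throughout this section, $\xi,p,d$ satisfy the hypotheses of Theorem~\ref{thm:main}.

\begin{definition}
A closed point $P$ of degree $e$ is \emph{spread} if, for every nonzero linear map $\lambda:K_P\to\mb F_p$, at least $e\sqrt n$ pairs $a<b$ satisfy $\lambda(z_az_b)\ne0$. We use the same term for vectors $z\in\mb F_{p^e}^m$.
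\end{definition}

If $P$ is spread, then \eqref{eq:fourier} gives $\mc L(g(P))\le p^{-e}(1+1/(2n))$. By \eqref{eq:step}, any $k$ specified polynomials among $\partial_1f,\dots,\partial_mf,f$ therefore satisfy
\begin{equation}\label{eq:spread}
\mb P[\text{all $k$ vanish at }P\mid f_*]\le2p^{-ek}.
\end{equation}
There are at most $p^{em}$ closed points of degree $e$. Hence the expected number of spread points of degree $e$ in $Z_p$ is at most $2p^{-e}$. The goal of this section is to show that $Z_p$ contains nothing else.

\begin{theorem}[Structure theorem]\label{thm:structure}
There is $\kappa>0$ such that the following holds with probability $1-\exp(-\Omega(n))$. The scheme $Z_p$ is finite, and each of its points is spread and has more than $\kappa n$ nonzero coordinates.
\end{theorem}

\subsection{Reduction to thick varieties}
Call a variety \emph{thick} if it has more than $\kappa n$ nonzero coordinates and $\dim U^2\le C_0n$.

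\begin{lemma}\label{lem:thin}
There are $\kappa>0$ and $C_0\ge1$ such that, with probability $1-\exp(-\Omega(n))$, every variety in $Z_p$ is thick.
\end{lemma}
\begin{proof}
Fix $S\subseteq[m]$ of size $\lfloor\kappa n\rfloor$. Apply Lemma~\ref{lem:cut} to all subvarieties of the coordinate subspace $\mb A^S$ and to the polynomials $\partial_if$ with $i\notin S$. The coefficient of $x_i$ in $f$ affects only $\partial_if$, where it is the constant term. So we may take $\theta=\beta$. Summing over $S$, the probability that $Z_p$ contains a variety with at most $\kappa n$ nonzero coordinates is at most
\[\binom n{\le\kappa n}^2d^{\kappa n}\beta^{m-2\kappa n}.\]
This is exponentially small if $\kappa$ is small.

Next, apply Lemma~\ref{lem:cut} in $\mb A^m$ to all $n$ polynomials and to the varieties with $\dim U^2>C_0n$. By \eqref{eq:step} and Odlyzko's bound, we may take $\theta=\beta^{C_0n}$. As $n-m=1$, the resulting bound is at most $(2d)^n\beta^{C_0n}$. This is exponentially small if $C_0$ is large.
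\end{proof}

\subsection{Covering the thick varieties}
Fix $\kappa$ and $C_0$ as above. Then fix $\epsilon>0$ so small that
\begin{equation}\label{eq:eps}
\epsilon\le\frac\kappa4,\qquad\epsilon\le\frac1{200C_0},\qquad\binom n{\le2\epsilon n}^2d^{2\epsilon n}\le p^{n/20}.
\end{equation}

\begin{lemma}[Covering]\label{lem:cover}
For each integer $1\le\tau\le C_0n$ there is a list $\mc C_\tau$ of triples $(V,J,J')$ with the following properties.
\begin{enumerate}
\item The sets $J,J'\subseteq[m]$ are disjoint, $|J|\le2\epsilon n$, and $|J'|=\lceil\epsilon n\rceil$. The variety $V$ has dimension $|J|$.
\item The sum of $\deg V$ over $\mc C_\tau$ is at most $p^{1.1\tau n}$.
\item For every thick $Y$, there are $\tau$ and a triple in $\mc C_\tau$ such that $Y\subseteq V$, the coordinates of $Y$ in $J'$ are nonzero, and one of the following holds:
\[\textup{(a)}\ \dim U_J^4\ge3\tau/2;\qquad\textup{(b)}\ U_J^4=K_Y\text{ and }\dim K_Y\le2C_0n.\]
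\end{enumerate}
\end{lemma}
\begin{proof}
Given a thick $Y$, we construct $J$, $V$, and a subspace $T$ with $U_J\subseteq T\subseteq U_J^2$. We then put $\tau=\dim T$, which is at most $C_0n$.

\textbf{Case 1: $\dim U-1\le\epsilon n$.} Choose $J$ so that $1$ and the $z_a$ with $a\in J$ form a basis of $U$, and put $T=U$. Every other coordinate of $Y$ is an affine function of those in $J$. Let $V$ be the affine subspace defined by these relations. Given $J$, there are at most $p^{\tau n}$ choices for $V$.

\textbf{Case 2: $\dim U-1>\epsilon n$.} Start with a set $J$ of $\lfloor\epsilon n\rfloor$ indices for which $1$ and the $z_a$ with $a\in J$ are linearly independent. Fix $J_0\subseteq J$ of size $D=\lceil C_0/\epsilon\rceil$, and put $T=U_{J_0}U_J$. As long as some $i$ satisfies
\[uz_i\notin T\quad\text{for all nonzero }u\in U_{J_0},\]
add $i$ to $J$ and update $T$. Each step raises $\dim T$ by at least $D+1$. Since $T\subseteq U^2$, there are at most $\epsilon n$ steps. At the end, $|J|\le2\epsilon n$ and $\tau>\epsilon n$.

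Choose $\tau$ monomials of degree at most $2$ in the variables $x_J$ whose values form a basis of $T$. For each $i\notin J$ we now have
\[z_i=v_i(z_J)/u_i(z_{J_0}),\]
where $v_i$ is a linear combination of these monomials, $u_i$ has degree at most $1$, and $u_i(z_{J_0})\ne0$. Let $V$ be the closure of the graph of the rational map $(v_i/u_i)_{i\notin J}$. It contains $Y$ and has dimension $|J|$. It is a component of the intersection of the quadrics $u_ix_i=v_i$, so $\deg V\le2^n$ by B\'ezout's inequality. Given $J$ and $J_0$, the number of choices for $V$ is at most $n^{2\tau}p^{(\tau+D+1)n}$.

In both cases $\epsilon\le\kappa/4$ lets us choose $J'$ among the nonzero coordinates outside $J$. Let $\mc C_\tau$ consist of all triples obtained with the given value of $\tau$. By \eqref{eq:eps}, Case 1 contributes at most $p^{\tau n+n/20}$ to the sum in (2). Case 2 contributes at most $p^{(1+o(1))\tau n}$, because there $\tau>\epsilon n$. This proves (2).

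Finally, $T$ contains $1$ and generates $K_Y$, and $T^2\subseteq U_J^4$. If $\dim T^2\ge3\tau/2$, we have (a). Otherwise Lemma~\ref{lem:growth} gives $T^2=K_Y$, and we have (b).
\end{proof}

The matching probability estimate uses coefficients that each affect only one of the chosen equations.

\begin{lemma}\label{lem:row}
Let $J,J'$ be as in Lemma~\ref{lem:cover}(1). Let $W$ be a variety whose coordinates in $J'$ are nonzero and for which $\dim U_J^4\ge h$, where $1\le h\le2C_0n$. Let $i\notin J\cup J'$. Given all the other $\partial_{i'}f$ with $i'\notin J\cup J'$, the polynomial $\partial_if$ vanishes on $W$ with probability at most $p^{-h}(1+1/(2n))$.
\end{lemma}
\begin{proof}
Consider the monomials $x_i\mu\nu$, where $\mu$ is a product of two distinct variables from $J'$ and $\nu$ is a monomial of degree at most $4$ in $x_J$. They are distinct and have degree at most $7$. Their coefficients do not occur in the other $\partial_{i'}f$, and they contribute $\sum\xi_{x_i\mu\nu}\mu\nu$ to $\partial_if$. Condition on all remaining coefficients. Lemma~\ref{lem:holder} with $M=\binom{|J'|}2$ bounds the probability by $p^{-h}+\exp(-\Omega(n^2))$, which suffices.

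If $\xi$ is uniform modulo $p$, use only $\mu=1$. This requires only $d\ge5$, and the probability is at most $p^{-h}$.
\end{proof}

\subsection{Points that are not spread}
Alternative (b) leaves closed points of degree $O(n)$. Nearly all of these are spread.

\begin{lemma}\label{lem:few}
For $1\le e\le2C_0n$, at most $p^{(1-1/(20C_0))en}$ vectors $z\in\mb F_{p^e}^m$ are not spread.
\end{lemma}
\begin{proof}
To specify such a $z$, first choose the offending functional $\lambda$. Next choose the array $(\lambda(z_az_b))_{a<b}$, which has fewer than $e\sqrt n$ nonzero entries. Then choose the set $S$ of indices $a$ for which $z_a$ is outside the span of $z_1,\dots,z_{a-1}$. As $|S|\le e$, these data have at most $p^e(pn^2)^{e\sqrt n}n^e=p^{o(en)}$ values.

Now choose $z_1,\dots,z_m$ in order, and put $r_a=|S\cap[a-1]|$. The form $(x,y)\mapsto\lambda(xy)$ is nondegenerate, so the array leaves at most $p^{e-r_a}$ choices for $z_a$. If $a\notin S$, there are also at most $p^{r_a}$ choices, and hence at most $p^{e/2}$.

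If $|S|\le m/2$, the total number of choices is at most $p^{em-em/4}$. If $|S|>m/2$, then $\sum_{a\in S}r_a\ge n^2/9\ge en/(18C_0)$, and the total is at most $p^{em-en/(18C_0)}$.
\end{proof}

\subsection{Proof of the structure theorem}
\begin{proof}[Proof of Theorem~\ref{thm:structure}]
By Lemma~\ref{lem:thin}, it is enough to treat thick varieties. For $J,J'$ as above, the number $N$ of indices outside $J\cup J'$ is at least $(1-4\epsilon)n$.

Fix $(V,J,J')\in\mc C_\tau$. Let $\mc W$ consist of the subvarieties of $V$ that have nonzero coordinates in $J'$ and satisfy (a). This family is closed under passing to larger subvarieties. Apply Lemma~\ref{lem:cut} to the $N$ polynomials $\partial_if$ with $i\notin J\cup J'$, taking $\theta$ from Lemma~\ref{lem:row} with $h=3\tau/2$. Here $N-\dim V\ge(1-6\epsilon)n$. Sum over the lists and use \eqref{eq:eps}. The probability that $Z_p$ contains a thick variety of type (a) is at most
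\[\sum_{\tau\ge1}p^{1.1\tau n}\cdot p^{n/20}\cdot2p^{-\frac32(1-6\epsilon)\tau n}\le2\sum_{\tau\ge1}p^{-\tau n/4}.\]

A thick variety of type (b) is a closed point of degree $e\le2C_0n$. By Lemma~\ref{lem:row} with $h=e$, it lies in $Z_p$ with probability at most $2p^{-(1-4\epsilon)en}$. By Lemma~\ref{lem:few}, the expected number of such points in $Z_p$ that are not spread is at most
\[2\sum_{e\ge1}p^{(4\epsilon-1/(20C_0))en}=\exp(-\Omega(n)).\]
Outside these events, every component of $Z_p$ is a thick, spread closed point.
\end{proof}

\section{Points over a fixed finite ring}\label{sec:rings}

In this section we assume only that $d\ge3$ and that $\xi$ is not constant modulo the prime $\ell$. The estimates are in the spirit of the moment method for random symmetric matrices \cite{Wood}. Let $R$ be a nonzero finite commutative $\mb F_\ell$-algebra. We call $z\in R^m$ \emph{generating} if its coordinates generate $R$ as an $\mb F_\ell$-algebra. We call it \emph{balanced} if every element of $R$ occurs at least $m/(2|R|)$ times among its coordinates.

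\begin{lemma}\label{lem:balanced}
Fix $R$ and $r\ge0$. Consider the generating, unbalanced $z\in R^m$ for which $\partial_if(z)=0$ for all but at most $r$ indices $i$. Their expected number is $\exp(-\Omega(n))$.
\end{lemma}
\begin{proof}
Call a value \emph{popular} if it occurs at least $\sqrt n$ times in $z$, and let $A$ be the span of the popular values. For a given $A$ there are at most $|A|^m\exp(o(n))$ vectors $z$.

Let $J$ contain all indices with unpopular values and $\lceil\sqrt n\rceil$ indices for each popular value. Then $|J|=O(\sqrt n)$. For $i\notin J$, consider the coefficients of $x_i\mu$, where $\mu$ is a monomial of degree at most $2$ in $x_J$. Condition on all other coefficients. The events $\partial_if(z)=0$ with $i\notin J$ become independent. Each has probability at most $\mc L(X)$, where $X=\sum_\mu\xi_\mu\mu(z)$.

Let $X_1$ be the part of $X$ coming from nonconstant monomials in the indices with popular values. By \eqref{eq:fourier}, $X_1$ is uniform on $A+A^2$ up to an error $\exp(-\Omega(\sqrt n))$.

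Suppose that $A\ne R$. If $A^2\not\subseteq A$, then $\mc L(X)\le(1+o(1))/(\ell|A|)$. If $A^2\subseteq A$, then, since $z$ is generating, either $1$ or some unpopular coordinate lies outside $A$. The value of $X$ modulo $A$ then determines the corresponding coefficient modulo $\ell$, given the others. In both cases $\mc L(X)\le(\beta_\ell+o(1))/|A|$. Allowing $n^r$ choices for the exceptional indices, these vectors contribute at most $\beta_\ell^m\exp(o(n))$.

If $A=R$, each $z$ has probability at most $|R|^{-m}\exp(o(n))$. By the Chernoff bound, only $|R|^m\exp(-\Omega(n))$ vectors are unbalanced.
\end{proof}

\begin{lemma}\label{lem:equi}
Fix a finite field $K$ of characteristic $\ell$. For every balanced $z\in K^m$,
\[\mb P[f(z)=\partial_1f(z)=\dots=\partial_mf(z)=0]\le2|K|^{-n}.\]
\end{lemma}
\begin{proof}
A linear functional on $K^n$ is given by $(\eta_0,\dots,\eta_m)\in K^n$ through the trace. In the ring $K[\iota]$ with $\iota^2=0$, put $w_i=z_i+\iota\eta_i$ and $\lambda(a+\iota b)=\Tr(\eta_0a+b)$. The functional takes the following value on the contribution of a monomial $\mu$:
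\[\Tr\Big(\eta_0\mu(z)+\sum_i\eta_i\partial_i\mu(z)\Big)=\lambda(\mu(w)).\]
By \eqref{eq:fourier}, it suffices to show that, unless all the $\eta_i$ vanish, this value is nonzero for $\Omega(n^2)$ monomials.

Let $A$ be the span of the values that occur at least $m/(2|K|^2)$ times in $w$. Since $z$ is balanced, $A$ projects onto $K$. In particular it contains a unit $\omega=1+\iota\theta$ with $\theta\in K$. Take a product of two such frequent values with either $1$ or a fixed $w_i$. It equals $\mu(w)$ for $\Omega(n^2)$ monomials of degree at most $3$. So we may assume that $\lambda$ vanishes on $A^2$ and on every $w_iA^2$, and hence on $A^3$.

Put $B=\omega^{-1}A$, which contains $1$. If $B^2$ contained a nonzero element of $\iota K$, then $A^3$ would contain $\iota K$, on which $\lambda$ does not vanish. Thus $B^2$ projects injectively to $K$, and so $B^2=B$. This means that $B$ is the graph of a derivation of $K$. A finite field has no nonzero derivation, so $B=K$.

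Now $\lambda(\omega^2K)=\lambda(\omega^3K)=0$ gives $\eta_0+2\theta=\eta_0+3\theta=0$, whence $\theta=\eta_0=0$. Finally, $\lambda(w_iK)=0$ gives $\eta_i=0$ for each $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Fix a prime $\ell$ modulo which $\xi$ is not constant. Every sufficiently large prime has this property. A singular point of degree at most $L$ over $\mb Q$ reduces to a closed point of $\mc Z_\ell$ of degree at most $L$.

By Lemma~\ref{lem:balanced} and a union bound over the charts, with probability $1-o(1)$ all such closed points are balanced in every chart containing them. Each then lies in at least $n/4$ charts. By Lemma~\ref{lem:equi}, the expected number of balanced singular points of degree $e$ in one chart is at most $2\ell^{-e}$. The probability in question is therefore at most
\[o(1)+\sum_{e\le L}8\ell^{-e}\le o(1)+16/\ell.\]
Let $n\to\infty$ and then $\ell\to\infty$.
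\end{proof}

\section{Multiplicities}\label{sec:mult}

We return to the hypotheses of Theorem~\ref{thm:main}. Many conjugates of a singular point could reduce to the same point modulo $p$, so we must also control the local rings of $Z_p$. By \eqref{eq:frob}, the Jacobian matrix of $(\partial_1f,\dots,\partial_mf)$ is the Hessian of $f_*$. Let $r(P)$ be its corank at a closed point $P$. We bound $r(P)$ by exposing one row and column at a time, as in \cite{CTV}.

\begin{lemma}\label{lem:corank}
For every closed point $P$ and every $r_0\ge0$, we have $\mb P[r(P)>r_0]\le\beta^{r_0}/(1-\beta)$.
\end{lemma}
\begin{proof}
Condition on all coefficients except those of the monomials $x_ax_b$ with $a<b$, which belong to $f_*$. The Hessian at $P$ is then a symmetric matrix with fixed diagonal. Its entries above the diagonal are independent and have $\mc L\le\beta$.

Let $c_i$ be the corank of the leading $i\times i$ minor. We always have $c_{i+1}\le c_i+1$. If the new column is outside the column space of this minor, then $c_{i+1}=c_i-1$. By Odlyzko's bound, this fails with probability at most $\beta^{c_i}$. Hence $\mb E\beta^{-c_{i+1}}\le\beta\,\mb E\beta^{-c_i}+\beta^{-1}$. By induction, $\mb E\beta^{-c_m}\le\beta^{-1}/(1-\beta)$, and Markov's inequality finishes the proof.
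\end{proof}

\begin{lemma}\label{lem:local}
Let $K$ be a finite field of characteristic $p$, and let $\mc O=K[[y_1,\dots,y_r]]$ have maximal ideal $\mathfrak m$. Let $\gamma_1,\dots,\gamma_r\in\mc O$ be independent and Haar distributed. Then
\[\delta_k:=\sup_{D_1,\dots,D_r\in\mc O}\mb P\big[\mathfrak m^{k-1}\not\subseteq(D_1+\gamma_1^p,\dots,D_r+\gamma_r^p)\big]\to0\quad\text{as }k\to\infty.\]
The event depends only on the $D_i$ and $\gamma_i$ modulo $\mathfrak m^k$.
\end{lemma}
\begin{proof}
The last assertion is Nakayama's lemma. Fix the $D_i$. Let $\mathfrak q$ be a prime ideal with $\dim\mc O/\mathfrak q>0$. The set $\{\gamma:D_i+\gamma^p\in\mathfrak q\}$ is empty or a coset of $\mathfrak q$, so it has measure zero. Apply this to the minimal primes over the ideal of the first $i-1$ generators. Almost surely, each new generator lowers the dimension as long as it is positive. Thus the full ideal almost surely contains a power of $\mathfrak m$.

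The probabilities therefore decrease to $0$ for each $(D_i)$. They are continuous functions on the compact space $\mc O^r$, so the convergence is uniform by Dini's theorem.
\end{proof}

\begin{proposition}\label{prop:mult}
For all $e\ge1$ and $\eta>0$ there is $L_0$ with the following property. For large $n$, the expected number of spread points $P\in Z_p$ of degree $e$ with $\dim_{\mb F_p}\mc O_{Z_p,P}>L_0$ is at most $\eta$.
\end{proposition}
\begin{proof}
By \eqref{eq:spread} and Lemma~\ref{lem:corank}, the points with $r(P)>r_0$ contribute at most $2\beta^{r_0}/(1-\beta)$. Fix $r_0$ so that this is at most $\eta/2$. Put $K=\mb F_{p^e}$, and let $k\ge2$ be chosen below.

Condition on $f_*$, and fix a spread point $P$ of degree $e$ with $r=r(P)\le r_0$. Choose a set $I$ of $m-r$ linearly independent rows of the Hessian at $P$. Reveal $g_i$ for $i\in I$. By \eqref{eq:spread}, the polynomials $\partial_if$ with $i\in I$ all vanish at $P$ with probability at most $2p^{-e(m-r)}$.

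When they do, they define a scheme that is smooth of dimension $r$ at $P$. Identify its completed local ring with $\mc O=K[[y_1,\dots,y_r]]$, and put $R=\mc O/\mathfrak m^k$. The coordinate functions give a generating vector $z\in R^m$. This vector determines $P$ and satisfies $\partial_if(z)=0$ for all $i\in I$. By Lemma~\ref{lem:balanced}, the points $P$ for which $z$ is unbalanced contribute $o(1)$ in total.

Suppose that $z$ is balanced. It depends only on $f_*$ and the $g_i$ with $i\in I$. Apply \eqref{eq:fourier} to the linear terms of the remaining $g_i$. The $r$ values $g_i(z)$ with $i\in[m]\setminus I$ are then independent, and each is within $o(1)$ of uniform on $R$. By Lemma~\ref{lem:local}, with probability at least $1-\delta_k-o(1)$, the corresponding elements $\partial_if_*+g_i^p$ generate an ideal of $\mc O$ containing $\mathfrak m^{k-1}$. In that case either $P\notin Z_p$ or
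\[\dim_{\mb F_p}\mc O_{Z_p,P}\le\dim_{\mb F_p}R\le L_0:=e\binom{r_0+k}{r_0}.\]

Sum over the at most $p^{em}$ points $P$. Those with $r(P)\le r_0$ contribute at most $2p^{er_0}\delta_k+o(1)$, where $\delta_k$ is maximized over $r\le r_0$. Choose $k$ so that $2p^{er_0}\delta_k<\eta/4$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:bertini}}

Let $\mc G$ be the event that the conclusion of Theorem~\ref{thm:structure} holds in all $n$ charts. Then $\mb P[\mc G]=1-o(1)$. On $\mc G$, the scheme $\mc Z_p$ is finite and each of its points lies in more than $\kappa n$ charts. Let $N_e$ be the number of closed points of $\mc Z_p$ of degree $e$. Averaging over the charts and using \eqref{eq:spread}, we get
\begin{equation}\label{eq:Ne}
\mb E[N_e\mathbf 1_{\mc G}]\le2\kappa^{-1}p^{-e}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\eta>0$. By \eqref{eq:Ne}, there is $E$ such that, with probability at least $1-\eta-o(1)$, the scheme $\mc Z_p$ has at most $E$ points, each of degree at most $E$. Apply Proposition~\ref{prop:mult} for each $e\le E$, with $\kappa\eta/E$ in place of $\eta$, and average over the charts as before. This bounds the dimensions of all local rings of $\mc Z_p$, outside a further event of probability at most $\eta$. So there is $L$, independent of $n$, such that
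\begin{equation}\label{eq:tight}
\mb P[\mc Z_p\text{ is finite and }\dim_{\mb F_p}\Gamma(\mc Z_p,\mc O_{\mc Z_p})\le L]\ge1-2\eta-o(1).
\end{equation}

Suppose that $F$ is singular. Its singular scheme over $\mb Q$ then has a closed point, say of degree $e$. The closure of this point in $\mb P^{n-1}_{\mb Z}$ is finite and flat of rank $e$ over $\mb Z$. The form $F$ and its partial derivatives vanish on this closure. Its fibre over $p$ is therefore a closed subscheme of $\mc Z_p$ whose coordinate ring has dimension $e$ over $\mb F_p$. On the event in \eqref{eq:tight}, this forces $e\le L$. Theorem~\ref{thm:bounded} now gives $\mb P[F\text{ is singular}]\le2\eta+o(1)$, and $\eta$ was arbitrary.

For the last assertion, take $p=3$ for signs and $p=2$ for bits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bertini}]
Take $\xi$ uniform on $\{0,\dots,p-1\}$. We claim that the $N_e$ converge jointly to independent Poisson variables with means $\sigma_e=1/(e(p^e-1))$. To see this, we compute their mixed factorial moments.

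The number of closed points of degree $e$ in $\mb P^{n-1}$ is $(1+o(1))\sigma_ep^{en}$. Consider tuples of distinct closed points with prescribed degrees, of total degree $D$. Let $s\le D$ be the dimension of the subspace $\Lambda\subseteq\mb F_p^n$ that a tuple spans. For each $s$ there are $O(p^{s(n-s)})$ tuples, so almost all tuples have $s=D$.

If $s=D$, change coordinates over $\overline{\mb F}_p$ so that the $D$ geometric points are coordinate points. Singularity at these points says that the coefficients of $x_a^{d-1}x_b$ vanish for all $a\le D$ and $b\le n$. Since $d\ge3$, these are $nD$ distinct monomials. So the probability is exactly $p^{-nD}$.

If $s<D$, change coordinates over $\mb F_p$ so that $\Lambda=\{x_{s+1}=\dots=x_n=0\}$. The restrictions $\partial_bF|_\Lambda$ with $b>s$ are independent uniform forms of degree $d-1\ge2$. The Hilbert function of the $D$ points increases strictly until it reaches $D$. Hence each of these forms vanishes on the tuple with probability at most $p^{-s-1}$. Such tuples contribute $O(p^{-(n-s)})=o(1)$ in total.

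The mixed factorial moments thus converge to the corresponding products of the $\sigma_e$, which proves the claim. By \eqref{eq:Ne}, a singular point of degree greater than $E$ exists with probability $O(p^{-E})+o(1)$. Letting $n\to\infty$ and then $E\to\infty$, we obtain
\[\mb P[\mc Z_p=\emptyset]\to\exp\Big(-\sum_{e\ge1}\sum_{k\ge1}\frac{p^{-ek}}e\Big)=\prod_{k\ge1}(1-p^{-k}).\qedhere\]
\end{proof}

\end{document}
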